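# Finite-time blow-up for the two-dimensional Oldroyd-B equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unforced two-dimensional Oldroyd-B system, the closure of the Hookean dumbbell model of dilute polymers, forms singularities in finite time. The conformation tensor is uniformly positive definite and the solvent viscosity is positive. The Reynolds and Weissenberg numbers are arbitrary. The data lie in a Hölder class in which the system is locally well posed.

## 1. Introduction

On $\mathbb T^2$ we consider
$$
\begin{aligned}
\mathrm{Re}\,(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla\pi&=\operatorname{div}\sigma+f,\qquad \operatorname{div}u=0,\\
\partial_t\sigma+u\cdot\nabla\sigma&=\nabla u\,\sigma+\sigma\nabla u^T+\mathsf a(I-\sigma).
\end{aligned}\tag{1}
$$
Here $\mathsf a$ is the inverse Weissenberg number. The viscosity and the coupling constant are normalized by the choice of time unit.

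Barrett and Süli [2] construct global weak solutions of bead-spring models by retaining a very small centre-of-mass diffusion. They point out that global existence is unknown for (1), the Hookean model without that diffusion. The best previous results are the following.

* The system is locally well posed [3], in particular for $(u,\sigma)\in C^{1,\alpha}\times C^\alpha$ with $0<\alpha<1$ [6, 8, 9]. Small solutions are global [3, 9].
* Large solutions are known to be global only for modified equations. These are the corotational model (weak solutions [17]) and the model with stress diffusion (regular solutions in two dimensions [7]).
* There are continuation criteria [3, 15, 16], and blow-up for a one-dimensional caricature [9].

To my knowledge, no finite-energy classical solution of (1) in two dimensions was known to break down. The recent blow-up constructions for the Euler and porous medium equations [1, 12] amplify small waves by inviscid mechanisms. They do not apply to (1), where the solvent alone is globally regular and the elastic stress damps waves.

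**Theorem.** *Let $\mathrm{Re}\ge0$, $\mathsf a\ge0$ and $f=0$. There are $\alpha>0$, a divergence-free $u_0\in C^{1,\alpha}(\mathbb T^2)$ and a uniformly positive definite $\sigma_0\in C^\alpha(\mathbb T^2)$ whose $C^{1,\alpha}\times C^\alpha$ solution has a finite lifespan $T$. Moreover,*
$$
\|\nabla u(t)\|_\infty+\|\sigma(t)\|_\infty\le\frac C{T-t},\qquad
\limsup_{t\uparrow T}|\sigma(t,0)|=\infty,\qquad \int_0^T|\nabla u(t,0)|\,dt=\infty .
$$

The centred Gaussian with covariance $\sigma$ solves the Hookean Fokker–Planck equation. So the kinetic Hookean dumbbell model without centre-of-mass diffusion blows up too. Trivial extension gives the same result on $\mathbb T^3$. The exponent $\alpha$ is small, as in Elgindi's theorem for the Euler equations [13]. I do not settle the case of $C^\infty$ data.

**The mechanism.** At the origin the deformation gradient is $\operatorname{diag}(e^\ell,e^{-\ell})$. We make $\ell$ zigzag with growing amplitude and speed.

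At a turning point of $\ell$, a tiny oscillation in the initial stress tilts the stretched polymers slightly. The reversed strain then amplifies the tilt enormously. The mean square of the tilt is a stress of essentially arbitrary shape. Many weak layers of this stress, on separated scales, accelerate the flow at the origin and then reverse it again.

The first layers after a turning point need a tilt that is not tiny. They are produced by passing through two turning points.

Summing weak layers is inspired by [13, 14]. The induction on scales follows the strategy of Córdoba, Martínez-Zoroa and Zheng [10, 11]. Lemma 2(b) is a form of Chemin's striated regularity [4].

## 2. Tools

We write $(\nabla u)_{ik}=\partial_ku_i$, $(\operatorname{div}\sigma)_i=\partial_k\sigma_{ik}$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The flow is $X(t,a)$, and $F=\nabla_aX$. If $V(a)$ is divergence free, then so is $FV$ as a function of $x=X(t,a)$.

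Let $\mathbb P$ be the Leray projection and $\mathcal R=\nabla(-\Delta)^{-1}\mathbb P\operatorname{div}$. At frequencies orthogonal to a unit vector $\tau$, the symbol of $\mathcal R$ is
$$
\mathsf m_\tau[S]=-(\tau\cdot S\tau^\perp)\,\tau\otimes\tau^\perp,\qquad\text{so that}\qquad \mathsf m_\tau[e_1\otimes e_1]_{21}=-\tau_1\tau_2^3 .
$$

We use local existence and uniqueness in $L^\infty_t(C^{1,\alpha}\times C^\alpha)$ [6, 8, 9]; the whole-space proofs apply on the torus. By the Schauder and transport estimates, Hölder norms of every order stay bounded, in terms of the data, as long as
$$
\mathfrak b(t)=1+\sup_{t'\le t}\big(\|\nabla u(t')\|_\infty+\|\sigma(t')\|_\infty\big)
$$
does.

All our solutions are *symmetric* under reflection in both axes. Thus $u_k$ is odd in $x_k$, and off-diagonal entries are odd in each variable. We have $\nabla u(t,0)=\dot\ell\operatorname{diag}(1,-1)$ with $\ell(0)=0$, and we call $\ell$ the *history*. Exchanging the axes changes $\ell$ to $-\ell$. All data are *prepared*, meaning that $\Delta u_0+\mathbb P(\operatorname{div}\sigma_0+f(0))=0$. A smooth force is used in the construction, but it will vanish near the blow-up time.

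**Lemma 1.** *Consider a smooth one-parameter family of solutions on $[0,T]$, $T\le1$, with area-preserving particle maps $X$. Let $\Xi,U,\Sigma$ be the parameter derivatives of $X$, $u\circ X$, $\sigma\circ X$, viewed as functions of $x$, and let $f'$ be that of $f$. Then*
$$
\sup_t\big(\|\Xi\|_{W^{1,4}}+\|\Sigma\|_4+\mathrm{Re}\|U\|_4\big)+\|\nabla U\|_{L^4_{t,x}}
\le C\,\mathfrak b(T)^Ce^{C\int_0^T\mathfrak b}\,\mathcal D,
$$
*where $\mathcal D=\|\Xi(0)\|_{W^{1,4}}+\|\Sigma(0)\|_4+\mathrm{Re}\|\mathbb PU(0)\|_{W^{1,4}}+\|f'\|_\infty$. The constant depends on $\mathrm{Re}$, $\mathsf a$, $f$ and $\|u\|_\infty$.*

*Proof.* Put $\Sigma'=\Sigma-\nabla\Xi\,\sigma-\sigma\nabla\Xi^T$ and $D_t=\partial_t+u\cdot\nabla$. Differentiating (1) gives $D_t\Xi=U$, $\operatorname{div}\Xi=0$, $\operatorname{div}U=\operatorname{tr}(\nabla u\nabla\Xi)$, and
$$
D_t\Sigma'=\nabla u\,\Sigma'+\Sigma'\nabla u^T-\mathsf a(\Sigma'+\nabla\Xi+\nabla\Xi^T),
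$$
$$
\mathrm{Re}\,D_tU-\Delta U+\nabla\pi'=\operatorname{div}\big(\Sigma-\nabla u\nabla\Xi-(\nabla u+\sigma-\pi I)\nabla\Xi^T\big)+\Xi\cdot\nabla f+f'.
$$
Since $\mathcal R\nabla\Xi^T=0$, the pressure term is a commutator. The theorem of Coifman, Rochberg and Weiss [5] gives $\|\mathcal R(\pi\nabla\Xi^T)\|_4\le C\|\pi\|_{BMO}\|\nabla\Xi\|_4$, and $\|\pi\|_{BMO}\le C\mathfrak b$.

Let $y=\|\Xi\|_{W^{1,4}}+\|\Sigma'\|_4$, so that $\dot y\le C\mathfrak by+\|U\|_{W^{1,4}}$. The gradient part of $U$ is determined by its divergence. Maximal $L^4$ regularity for $\mathbb PU$, with the bounded drift $u$, therefore yields
$$
\mathrm{Re}\|\mathbb PU(t)\|_4^4+\int_0^t\|U\|_{W^{1,4}}^4\le C\mathcal D^4+C\int_0^t(\mathfrak by)^4\qquad\text{for all }t.
$$
The bound on the integral persists with any nonincreasing weight inserted. Take the weight $\mathfrak b^{-3}e^{-C'\int\mathfrak b}$ with $C'$ large, and integrate the differential inequality for $y^4e^{-C'\int\mathfrak b}$. ∎

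Fix $\gamma\in(0,1/8)$ and $P\ge1$. Put $r_j=r_0e^{-Pj}$, $\mathcal A_j=\{r_{j+1}\le|x|\le r_{j-1}\}$ and $[\varphi]_j=r_j^\gamma[\varphi]_{C^\gamma(\mathcal A_j)}$. Let $\langle\sigma\rangle_j$ be the infimum of $[\sigma']_j+\sum_k[b_k]_j\sup_{\mathcal A_j}|V_k|$ over all representations
$$
\operatorname{div}\sigma=\operatorname{div}\Big(\sigma'+\sum_kb_k\otimes V_k\Big),\qquad\operatorname{div}V_k=0,\qquad\text{in }\mathcal A_j .
$$

**Lemma 2.** *For smooth compactly supported fields on $\mathbb R^2$ the following hold.*

*(a) $[\mathcal T\varphi]_j\le C\sum_ie^{-|i-j|/2}[\varphi]_i$ for every smooth homogeneous multiplier $\mathcal T$ of order zero.*

*(b) $[\mathcal R\sigma]_j\le C\sum_ie^{-|i-j|/2}\langle\sigma\rangle_i$ if $\sigma(-x)=\sigma(x)$.*

*(c) Suppose $\operatorname{div}(\varphi\tau+g)=0$ for a constant unit vector $\tau$, and let $S$ be a constant matrix. Then $\mathcal R(\varphi S)=\varphi\,\mathsf m_\tau[S]+|S|\,\mathcal Tg$, where $\mathcal T$ satisfies (a) uniformly.*

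*Proof.* (a) Subtract a constant. Use the Schauder estimate near $\mathcal A_j$ and the kernel bounds elsewhere.

(b) Split $\operatorname{div}\sigma$ by a radial partition of unity and rescale each piece to unit size. Test a piece against a mollifier of width $h$ centred at $x$, replacing $\sigma'$ by $\sigma'-\sigma'(x)$ and $b_k$ by $b_k-b_k(x)$. The result is $O(h^{\gamma-1}\langle\sigma\rangle_i)$. So the piece is bounded in $B^{\gamma-1}_{\infty,\infty}$. It is odd and so has mean zero. Its velocity gradient is therefore $C^\gamma$, smooth off the annulus, and $O(|x|^{-2})$ at infinity. Now sum over $i$.

(c) The symbol of $\mathcal R(\cdot\,S)-\mathsf m_\tau[S]$ vanishes where $k\cdot\tau=0$. It is thus a smooth multiple of $k\cdot\tau/|k|$, and $(k\cdot\tau)\hat\varphi=-k\cdot\hat g$. ∎

**Lemma 3.** *Let $h^*$ be continuous with $|h^*(w)|\le Ce^{2w}$, and let $c,\delta,w_*>0$. There is $\chi\ge0$, even in each variable, compactly supported off the axes and with $\sqrt\chi$ smooth, such that*
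$$
h(w):=\mathcal R\big[e^{2w}\chi(e^wx_1,e^{-w}x_2)\,e_2\otimes e_2\big]_{22}(0)
$$
*satisfies $|h-h^*|\le\delta e^{(2-c)w}$ for $w\le w_*$.*

*Proof.* Off the origin, the multiplier $-k_1^2k_2^2/|k|^4$ has kernel $\cos(4\arg x)/(4\pi|x|^2)$. Take
$$
\chi=\chi_1(\log|x_1x_2|)\,\chi_2\big(\tfrac12\log|x_1/x_2|\big),\qquad \textstyle\int\chi_1=2\pi .
$$
Then $h=e^{2w}\,\mathsf k*\chi_2$, where $\mathsf k=\frac14(\operatorname{sech}2w)''$. Since $\hat{\mathsf k}$ vanishes only at $0$, the Hahn–Banach theorem shows that $\mathsf k*C_c^\infty$ is dense in $C_0(\mathbb R)$.

Cut off $e^{-2w}h^*$ far to the left and beyond $w_*$, and approximate it with a signed $\chi_2$. Then add $C\psi^2(\cdot/W)$, with $\psi$ a bump function and $C$ large. This makes $\chi_2$ the square of a smooth function, and changes $\mathsf k*\chi_2$ by $O(W^{-2})$. ∎

We use two profiles.

* The *ramp* approximates a continuous nondecreasing function $\mathsf H$ with $\mathsf H=0$ for $w\le0$ and $\mathsf H=1$ for $w\ge\delta$.
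* The *mirror* approximates $-2e^{2w}$.

We take $P$ so large that their supports lie in $\{e^{-P/4}<|x_1|,|x_2|<e^{P/4}\}$.

## 3. The inductive step

### 3.1. The design

Let $M\ge10^{13}$, and put
$$
L_k=M^kL_0,\qquad S_k=10^{-4}L_{k-1},\qquad\kappa_k=e^{-S_k/100},\qquad\rho_k=e^{2L_k}/\kappa_k .
$$
Let $V_0=-L_0$ and $V_{k+1}=V_k+L_k+L_{k+1}$. Let $\mathsf z$ be the piecewise linear function with $\mathsf z(V_k)=(-1)^kL_k$.

Define a continuous speed $R(v)$ by $R(V_k)=\rho_k$ and the following slopes of $s\mapsto\log R(V_k+s)$:

| $s\in$ | $[0,s_*]$ | $[s_*,S_k-2]$ | $[S_k-2,S_k]$ | $[S_k,L_{k+1}]$ | $[L_{k+1},L_{k+1}+L_k]$ |
|---|---|---|---|---|---|
| slope | $0$ | $1$ | $0$ | $\beta_k$ | $1$ |

Continuity forces $2/M\le2-\beta_k\le4/M$.

A history *follows the design* if there is a clock $v(t)$, with $v(0)=0$, such that
$$
C_0^{-1}R(v)\le\dot v\le C_0R(v),\qquad|\ell-\mathsf z(v)|\le C_0,\qquad|\dot\ell|\le C_0\dot v. \tag{2}
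$$
Here $C_0$ is a large absolute constant. The time remaining after $t$ is then at most $Cs_*/R(v(t))$, and
$$
\int(1+e^{2|\ell|})\,dt=o(1),\qquad e^{2|\ell|}\le C\kappa_kR(v)\quad\text{for }|v-V_k|\le L_k. \tag{3}
$$

After the turning point $n\ge2$ we perform two steps. Orient the axes so that $\ell\approx+L_n$ at this turning point. Put $w=L_n-\ell$ and $\mathsf R(s)=R(V_n+s)$.

* Step A has parameters $s_0=s_*$, $s_{\rm end}=S_n-2$, $s_{\rm ex}=5$.
* Step B has parameters $s_0=S_n$, $s_{\rm end}=L_n+L_{n+1}$, $s_{\rm ex}=s_*+3$.

A history is *ready* for a step if it follows the design and ends with a time interval, the *window*, on which $w$ runs through $[s_0-1,s_0+2]$ and
$$
\Big|\frac{\dot w}{Z_o\mathsf R(s_0)}-1\Big|\le10^{-3}\ \text{ for a constant }Z_o\in[\tfrac12,1],\qquad|v-V_n-w|\le\tfrac1{10}.
$$
We also require $w\le s_0-1$ between the turning point and the window. Let $t_0$ be the time in the window at which $w=s_0$.

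**Constants.** They are chosen in the following order:

1. $M$, then $c\ll M^{-3}$, then $\gamma\ll c$;
2. the small numbers $\delta$ and $\eta$ of step A;
3. a large $s_*$;
4. the small numbers $\delta$ and $\eta$ of step B;
5. a large $L_0$.

Within a step, $C$ may depend on everything chosen before its $\eta$. In $C\delta$ and $O(\delta)$ it is independent of $\delta$, and in exponents it is absolute. The symbol $o(1)$ denotes a quantity made as small as we wish by $\eta$ and the later choices. Only $K$ and $K'$ depend on the solution that starts the induction.

**Proposition 4.** *Let $(u^o,\sigma^o)$ be a smooth symmetric solution with prepared data, whose history $\ell^o$ is ready for a step. Suppose that*

* *$\mathfrak b^o\le KR(v)$ and $\|u^o\|_\infty\le K$;*
* *$\|\sigma^o_0\|_{C^1}\le\mathcal B_o$, and $\sigma_0^o=I$ for $|x|\le1/\mathcal B_o$.*

*Then there is a smooth symmetric solution with the same force and with prepared data $\sigma_0=\sigma_0^o+\epsilon\,e_k\otimes e_k$, such that:*

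1. *$|\epsilon|\le Ce^{-S_n/3}$, and the new value of $\log\mathcal B_o$ is at most $2\cdot10^6\log\mathcal B_o+K'L_{n+1}$.*
2. *Its history is ready for the next step: B after A, and A at turning point $n+1$ after B. The new window lies in the old one.*
3. *Before the old window the clock is unchanged, and $|\dot\ell-\dot\ell^o|\le C\delta R(v)e^{-c(V_n+s_0-v)}$.*
4. *$\mathfrak b\le\max(\mathfrak b^o+e^{-L_n},CR(v))$ for the new clock, and $\|u\|_\infty\le\|u^o\|_\infty+e^{-L_n}$.*

The errors in 3 sum over all steps to $O(\delta)R(v)$, and their time integrals sum to $O(\delta)$. So a single $C_0$ serves throughout the induction. The proof occupies the rest of this section and Sections 4–7.

### 3.2. Layers and the bootstrap

Put $J=\lceil(s_{\rm end}-s_0)/\eta\rceil$ and $s_i=\min(s_0+\eta i,s_{\rm end})$. The layers $0\le i<J$ carry the ramp profile. In step B the layers $J\le i<J'=J+\lceil1/\eta\rceil$ carry the mirror profile. In step A, $J'=J$.

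Define $\ell_j$ by $\ell_j(0)=0$ and by letting $\dot\ell_j\operatorname{diag}(1,-1)$ be a smooth radial average of $\nabla u$ on $\mathcal A_j$. Put $w_j=L_n-\ell_j$ and $F_j=\operatorname{diag}(e^{\ell_j},e^{-\ell_j})$. The stress that layer $i$ should produce is
$$
\mathcal M_i=Z\,G_ie^{-2\ell_i}\,\Theta_i(F_i^{-1}x)\,e_2\otimes e_2,
$$
$$
G_i=\eta\mathsf R'(s_i)e^{2(L_n-s_i)},\qquad\Theta_i(a)=\chi\big(e^{L_n-s_i}a_1/r_i,\ e^{s_i-L_n}a_2/r_i\big).
$$
Derivatives of $\mathsf R$ are taken from within $[s_0,s_{\rm end}]$, so $\mathsf R\le\mathsf R'\le2\mathsf R$.

Sections 5 and 6 define a piecewise smooth path of perturbations $\epsilon$. It starts at $\epsilon=0$, and along it $Z$ runs through $[0,1]$. We treat all members of this compact family at once. We stop at the first time at which some member has $w_J=s_{\rm end}+s_{\rm ex}$, or at time $t_0+1.5/\mathsf R(s_0)$ if that is earlier. The member that finishes first will be the new solution.

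For $0\le j\le J$, let $v_j$ be the old clock before the window and $V_n+w_j$ in it. The bounded jump is immaterial. Put
$$
D_j=(V_n+s_j-v_j)_+,\qquad g_j=G_je^{-2\ell_j}.
$$
For other $j$, the quantities $s_j,v_j,D_j,g_j$, and the amplitudes $\epsilon_j,z_j$ below, are those of the nearest index in $[0,J]$. Let $\theta_j=e^{-\eta\operatorname{dist}(j,[0,J'])}$.

The bootstrap hypotheses are as follows. The range of $j$ in (B1) is fixed in Section 3.3, and $w_*$ is a large absolute multiple of $s_{\rm ex}$.

**(B1)** $[\nabla u]_j\le m_j:=\theta_j\big(\mathfrak m_j+C_1g_je^{cD_j}\mathbf 1_{t\ge t_\dagger}\big)$.

**(B2)** Before the window, $|\ell_j-\ell^o|\le\frac12$. In the window,
* $e^{-10}\le\dot w_j/\mathsf R(w_j\wedge s_j)\le3$ and $w_j\le s_j+w_*$ for $0\le j\le J$;
* $|w_j-w_J|\le w_*$ for $J\le j\le J'$.

**(B3)** $\mathfrak b\le\mathfrak b^o+C_2R(v_J)$ and $\|u\|_\infty\le K+1$.

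The time $t_\dagger$ and the weights $\mathfrak m_j$ are specified below. In every case their formulas give
$$
\mathfrak m_j\le o(1)\,\eta R(v_j)e^{-cD_j},\qquad g_je^{cD_j}\le C\eta R(v_j)e^{-cD_j},\qquad|\log(m_{j+1}/m_j)|\le C\eta\le\gamma. \tag{4}
$$
The second bound uses $2c<2-\beta_n$. The third uses $|\ell_{j+1}-\ell_j|\le C\int m_j\le C\eta$.

The main estimate, proved in Sections 4–6, is
$$
\Big[\nabla u-\mathbf 1_{t\ge t_\dagger}\sum_i\mathcal R\mathcal M_i\Big]_j\le\theta_j\Big(\tfrac14\mathfrak m_j+o(1)\,g_je^{cD_j}\mathbf 1_{t\ge t_\dagger}\Big),\qquad\sup_{\mathcal A_j}|\sigma|\le CR(v_j). \tag{5}
$$
Its proof uses (B1) only under time integrals. So it also holds at $t=0$ and at the times where the formula for $m_j$ changes.

### 3.3. Away from the new layers

Let $\mathcal B=e^{K'L_{n+1}}\mathcal B_o$, $r=\mathcal B^{-10^6}$, $r_0=r^2$ and $\bar r=r^{1/1000}$. The perturbation is supported in $\{|a|<r\}$. By (B3), the amplification factor in Lemma 1 is at most $e^{K'L_{n+1}}$.

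Put $\mathcal Z=(X,F,\nabla u\circ X,\sigma\circ X)$. We apply Lemma 1 to three families.

* *Time translations.* If $\mathrm{Re}>0$, then $\mathbb PU(0)=0$ because the data are prepared. We get $\|\partial_t\mathcal Z\|_{L^4}+\mathrm{Re}\sup_t\|D_tu\|_4\le\mathcal B$.
* *Relabellings.* Use divergence-free fields that vanish for $|a|\le\bar r/2$ and are constant for $|a|\ge\bar r$. We get $\|\nabla_a\mathcal Z\|_{L^4(|a|>\bar r)}\le\mathcal B/\bar r$. For the old solution, translations give $\|\mathcal Z^o\|_{W^{1,4}}\le\mathcal B$.
* *The path of perturbations.* We get $\|\mathcal Z-\mathcal Z^o\|_{L^4}\le\mathcal Br^{1/2}$.

Use $W^{1,4}\subset C^{1/4}$ in the variables $(t,a)$ and interpolate. For very short times use closeness at $t=0$ instead. This gives $|\mathcal Z-\mathcal Z^o|\le r^{1/10}$ for $|a|\ge\bar r$. A second interpolation gives
$$
\|(\nabla u-\nabla u^o,\ \sigma-\sigma^o)(t)\|_{C^{1/8}(|x|\ge\bar r^{1/2})}\le r^{1/100}. \tag{6}
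$$

Moreover $\nabla u=\mathcal R(\sigma-\sigma^o)+\Gamma$ with $\|\Gamma\|_{C^{1/8}}\le\mathcal B$. Here $\sigma-\sigma^o$ is cut off at unit scale and $\mathcal R$ acts on $\mathbb R^2$. The term $\Gamma$ contains the old stress, inertia, the force and the periodic correction.

We impose (B1) for $r_j\le\bar r^{1/4}$. On these annuli $\Gamma$ and $\sigma^o$ have seminorm at most $C\mathcal Br_j^{1/8}$. This, and the right side of (6) on the annuli it concerns, is far below every weight we use, since the weights exceed $e^{-CL_{n+1}-\eta|j|}$. We omit these terms from now on.

For $r_j\ge e^P\bar r^{1/2}$, (5) follows from (6). Particles in the smaller annuli have always been inside $\{|x|\le\bar r^{1/4}\}$, where $\sigma_0^o=I$.

### 3.4. Along trajectories

Fix a time $\bar t$ and an index $j$. Regard every Lagrangian quantity at a time $t\le\bar t$ as a function of the position at time $\bar t$. Measure it in the Banach algebra norm
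$$
\|\cdot\|=\sup_{\mathcal A_j}|\cdot|+[\,\cdot\,]_j .
$$
The symbol $O(\cdot)$ refers to this norm. Write $\ell=\ell_j$ and $E=\nabla u\circ X-\dot\ell\operatorname{diag}(1,-1)$.

Let $\bar v=v_j(\bar t)-v_j(t)$, so that $\bar v\le D_j(t)+C$. Apply (2), (4) and a continuity argument backwards in time. They show that at time $t$ the particles lie in annuli $\mathcal A_i$ with $|i-j|\le C(1+\bar v)$. They also show that the flow between $t$ and $\bar t$ is $Ce^{C\bar v}$-bi-Lipschitz. Chaining (B1) through these annuli gives
$$
\|E(t)\|\le\bar E(t):=Cm_j(t)e^{C\gamma\bar v}. \tag{7}
$$
The same transfer applies to any field with slowly varying seminorms. Put
$$
I_0=\int_0^t\bar E,\qquad I_+=\int_0^t\bar Ee^{2\ell},\qquad Q=e^{2\ell(t)}\int_0^t\bar Ee^{-2\ell}.
$$
By (4), $I_0\le C\eta$. By symmetry, $u_1/x_1=\int_0^1\partial_1u_1(\lambda x_1,x_2)\,d\lambda$, and similarly for $u_2/x_2$. Hence
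$$
X_1/a_1=e^{\ell}(1+O(I_0)),\qquad X_2/a_2=e^{-\ell}(1+O(I_0)). \tag{8}
$$
So the transported support of $\Theta_i$ meets $\mathcal A_j$ only if $|i-j|\le C(1+D_j)$. In that case
$$
\|\Theta_i(a)-\Theta_i(F_i^{-1}x)\|\le CI_0e^{C\gamma D_j}.
$$

Write $\xi:=Fe_2=d\,(q,1)$ and $Fe_1=p\xi+e_1/d$. Then
$$
\dot q=2(\dot\ell+E_{11})q+E_{12}-E_{21}q^2,\qquad\dot d/d=-\dot\ell-E_{11}+E_{21}q,\qquad\dot p=E_{21}/d^2. \tag{9}
$$
We will always have $Q=o(1)$. Therefore
$$
q=O(Q),\qquad d=e^{-\ell}(1+O(I_0)),\qquad p=O(I_+). \tag{10}
$$
For $\tau=(\omega,1)$ it follows that
$$
F\tau=(1+\omega p)\xi+\omega e_1/d=F_j\tau+|F_j\tau|\,O(I_0+Q+\omega I_+). \tag{11}
$$

Every nonconstant error below is at least linear in $E$, or is supported on a nearby layer. It therefore carries the factor $\theta_j$, which we omit. The losses written $\lessapprox$ absorb sums over nearby layers. They also absorb the replacement of $\ell_j$ by $\ell_i$, at relative cost $I_0$.

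## 4. Passage through a turning point

Consider the turning point $m$, where $m=n$ in step B and $m=n-1$ in step A. In this section orient the axes so that $\ell\approx+L_m$ there. Write $L,\rho,\kappa$ for $L_m,\rho_m,\kappa_m$. Put $\omega=e^{-2L}$ and $N=e^{100L_{n+1}}$.

The perturbation is $\epsilon\,e_1\otimes e_1$, where
$$
\epsilon=\sum_i\alpha_i(a)\cos\vartheta_i,\qquad\vartheta_i=N(|a_1|-\omega|a_2|)/r_i .
$$
The $\alpha_i$ have disjoint supports off the axes. They satisfy $|\alpha_i|\le C\epsilon_i$ and $r_i^k|\nabla^k\alpha_i|\le N^{0.6k}$ for $k=1,2$. The amplitudes satisfy
$$
e^{-3L}\le\epsilon_i\le\varsigma,\qquad \varsigma=e^{-S_n/3}\ \text{ in step B},\qquad\varsigma=e^{-L}\ \text{ in step A}.
$$

Let $\Lambda=\varsigma^{-1/100}$. Since $M$ is large, $e^{4L_{m-2}}\le\Lambda^{1/2}$. In this section $\lessapprox$ allows a factor $Ce^{CcL_{n+1}}$. This factor is below any fixed small power of $\Lambda$ and of $1/\kappa$. It covers all Hölder losses, including that of $\cos\vartheta_i$.

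We compute in the first quadrant, with $\tau=(\omega,1)$, and reflect. The stream function $\sum r_i\alpha_i\sin\vartheta_i/N$ shows that
$$
\epsilon F\tau+O(N^{-1/3})\ \text{ is divergence free}. \tag{12}
$$
Let $t_1$ be the time at which $v=V_m-L$. Let $t_2$ be the time at which $v=V_m+\frac18\log(1/\varsigma)$.

### 4.1. The early history

For $t<t_1$ take $\mathfrak m_j=\Lambda\epsilon_j\omega e^{cv}$. Since $c\gg\gamma$, we have $\bar E\le C\mathfrak m_j(\bar t)$. By (3), the matrix $\mathcal J=F_j^{-1}F$ satisfies
$$
\mathfrak j:=\sup_{t\le\bar t}\|\mathcal J-I\|\le C\int\bar Ee^{2|\ell|}=o(1)\,\mathfrak m_j(\bar t).
$$
With $\Phi=F(t)F(t')^{-1}$, the stress is
$$
\sigma=\int\Phi\Phi^T\,d\nu(t')+\epsilon e^{-\mathsf at}Fe_1\otimes Fe_1,\qquad d\nu=e^{-\mathsf at}\delta_0+\mathsf ae^{-\mathsf a(t-t')}dt'.
$$

Write $\Phi=\Phi_0+\Phi_1$, where $\Phi_0=F_j(t)F_j(t')^{-1}$, $\Phi_1=F_j(t)\mathcal J'F_j(t')^{-1}$ and $\mathcal J'=O(\mathfrak j)$. The columns of $\Phi_1$ are divergence free, so $\operatorname{div}(\Phi_0\Phi_1^T)=0$. Thus $\Phi\Phi^T$ has the same divergence as
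$$
\Phi_1\Phi_0^T-\Phi_0\Phi_1^T+\Phi_1\Phi_1^T=\big(\mathcal J'F_j(t')^{-2}-F_j(t')^{-2}\mathcal J'^T\big)+\Phi_1\Phi_1^T .
$$
We used that $F_jAF_j^T=A$ for antisymmetric $A$. By (3), the integral contributes at most $C(\mathfrak j+e^{2|\ell|}\mathfrak j^2)\le C\mathfrak j$ to $\langle\sigma\rangle_j$.

In this period $e^{4\ell}\le C\Lambda^{1/2}$. Apply (12) and Lemma 2(c) to the term containing $\epsilon$. Its contribution to $[\nabla u]_j$ is $\lessapprox\epsilon_j\Lambda^{1/2}(\omega+\mathfrak j)$. Both contributions are $o(1)\mathfrak m_j$, which proves (5).

### 4.2. The turning point

For $t_1\le t<t_2$ put
$$
\bar\ell=L-(V_m-v)_+,\qquad\mathsf w=\omega e^{4\bar\ell},\qquad\mathsf y=e^{-\bar\ell}+\varsigma^{1/2},\qquad\mathfrak m_j=\Lambda^2\epsilon_j\mathsf w .
$$
By (2) and (3), both $\varphi=\mathsf w$ and $\varphi=\mathsf w\mathsf y$ satisfy
$$
e^{2\bar\ell}\int_{t_1}^t\varphi\lessapprox\kappa\,\varphi(t). \tag{13}
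$$
Direct integration, together with Section 4.1, gives
$$
I_0+Q+\omega I_+\lessapprox\Lambda^2\epsilon_j\omega e^{2\bar\ell},\qquad|\ell_j-\ell^o|\lessapprox\Lambda^2\varsigma\,\omega e^{2\bar\ell}. \tag{14}
$$

Let $\sigma^0$ be the spatially constant stress produced by the history $\ell_j$. Let $\mathcal L[E]$ solve the stress equation linearized about $\sigma^0$, with velocity gradient perturbation $E$ and zero data at $t_1$. The three scalar equations decouple and give $\|\mathcal L[E]\|\le Ce^{2\bar\ell}\int_{t_1}^t\|E\|$. Write
$$
\sigma=\sigma^0+\epsilon e^{2\ell-\mathsf at}e_1\otimes e_1+\mathcal L[E]+\mathcal N .
$$
Then $\mathcal N(t_1)=O(\mathfrak j)$, and $\mathcal N$ has source $E(\sigma-\sigma^0)+(\sigma-\sigma^0)E^T$. Its propagator is at most $Ce^{2(v(t)-v(t'))}$, which gains at most $\varsigma^{-1/4}$ after the turning point. So Gronwall's inequality and (13) give
$$
\|\mathcal N\|\lessapprox\epsilon_j\mathsf w\,\big(\Lambda e^{-\bar\ell}+\Lambda^4\varsigma^{3/4}\big)\le\Lambda\epsilon_j\mathsf w\mathsf y .
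$$

Let $F^o=\operatorname{diag}(e^{\ell^o},e^{-\ell^o})$, let $\mathcal L^o$ be the corresponding linearization, and let $\hat\tau=F^o\tau/|F^o\tau|$. Define a matrix $W(t)$ by the Volterra equation
$$
W=\mathsf m_{\hat\tau}[\mathsf S],\qquad\mathsf S=e^{2\ell^o-\mathsf at}e_1\otimes e_1+\mathcal L^o[W].
$$
By (13), $|W|\le C\mathsf w$ and
$$
W_{21}=-e^{2\ell^o}\hat\tau_1\hat\tau_2^3+o(1)\,\mathsf w. \tag{15}
$$

By (11), (12), (14) and Lemma 2(c), $[\mathcal R(\epsilon\mathsf S)-\epsilon W]_j\lessapprox\Lambda^2\varsigma\epsilon_j\mathsf w$. Up to an error of the same size, $\sigma-\sigma^0-\epsilon\mathsf S=\mathcal L[E-\epsilon W]+\mathcal N$. The smooth averages of $\epsilon W$ are negligible, because $\epsilon$ oscillates.

Let $\mathcal Y=\sup_{j,t}[\nabla u-\epsilon W]_j/(\theta_j\epsilon_j\mathsf w\mathsf y)$. By (7), (13) and Lemma 2, $\mathcal Y\lessapprox\kappa\mathcal Y+\Lambda$. Hence
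$$
\|E-\epsilon W\|\lessapprox\Lambda\epsilon_j\mathsf w\mathsf y. \tag{16}
$$
This proves (5) up to time $t_2$.

### 4.3. The stress after the turning point

**Lemma 5.** *There is a number $\mathcal K\asymp(\kappa e^{2L})^2$, depending only on $\ell^o$, with the following property. Suppose that on the next leg, for $t\ge t_2$, we have $m_j\lessapprox\Lambda^2\epsilon_je^{2L}+\mathcal K\epsilon_j^2e^{-2\ell}$. Then there*
$$
\sigma=(h+\mathcal K\epsilon^2)\,\xi\otimes\xi+h'e^{2\ell}e_1\otimes e_1+O\big(\epsilon_je^{2L}+\varsigma^{1/6}\mathcal K\epsilon_j^2e^{-2\ell}\big), \tag{17}
$$
*where $h$ and $h'$ are spatially constant and equal to $1+o(1)$.*

*Proof.* Write
$$
\sigma=H_{22}\,\xi\otimes\xi+H_{12}\,(\xi\otimes e_1+e_1\otimes\xi)/d+H_{11}\,e_1\otimes e_1/d^2 .
$$
By (9), the stress equation becomes
$$
\dot H_{11}=\mathsf a\big(d^2(1+q^2)-H_{11}\big),\quad
\dot H_{12}=\dot pH_{11}-\mathsf a(q+H_{12}),\quad
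\dot H_{22}=2\dot pH_{12}+\mathsf a(d^{-2}-H_{22}),
$$
with initial values $1+\epsilon$, $0$ and $1$. Let $h'$ and $h$ be the values of $H_{11}$ and $H_{22}$ when $E=0$ and $\epsilon=0$.

Put $\dot{\mathsf p}=W_{21}e^{2\ell^o}$ with $\mathsf p(t_1)=0$. The main term in (15) has a fixed sign, so
$$
\int_{t_1}^{t_2}|\dot{\mathsf p}|=(1+o(1))\,|\mathsf p(t_2)|\asymp e^{4L}/\rho=\kappa e^{2L}.
$$
Solve $\dot h_1=\dot{\mathsf p}\,h'-\mathsf ah_1$ and $\dot h_2=2\dot{\mathsf p}\,h_1-\mathsf ah_2$ with zero data at $t_1$, computing $h'$ from $\ell^o$. Set $\mathcal K=h_2(t_2)=(1+o(1))\mathsf p(t_2)^2$.

By (9), (14), (16) and the hypothesis,
$$
\int_0^{t_2}\|\dot p-\epsilon\dot{\mathsf p}\,\mathbf 1_{t>t_1}\|\lessapprox\Lambda\varsigma^{1/2}\sqrt{\mathcal K}\,\epsilon_j,\qquad
\int_{t_2}^t\|\dot p\|\lessapprox\Lambda^2\varsigma^{1/4}\sqrt{\mathcal K}\,\epsilon_j .
$$
Also
$$
I_0+Q\lessapprox\Lambda^2\epsilon_j+\mathcal K\epsilon_j^2\int_{t_2}^te^{-2\ell},\qquad Q\le o(1)+CI_0 .
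$$

The sources $\mathsf aq$ and $\mathsf a(d^{-2}-e^{2\ell})$ therefore change $H_{22}$ by $\lessapprox\Lambda^2\epsilon_j+\varsigma\mathcal K\epsilon_j^2$. This is admissible in (17) because $\epsilon_j\ge e^{-3L}$. The factor $e^{-\mathsf a(t-t_2)}$ equals $1+O(e^{-L})$. We conclude that
$$
H_{22}=h+\mathcal K\epsilon^2+O(\varsigma^{1/6}\mathcal K\epsilon_j^2),\qquad\|H_{12}\|\lessapprox\kappa\epsilon_je^{2L},\qquad\|H_{11}-h'\|\lessapprox\epsilon_j+I_0+Q .
$$
Finally, $e^{2\ell}(\epsilon_j+I_0+Q)\lessapprox\Lambda^2\varsigma^{1/4}\epsilon_je^{2L}$ for $t\ge t_2$. This gives (17). ∎

## 5. The stress in step B

Take
$$
\alpha_i=\lambda\sqrt{2G_i\Theta_i/\mathcal K}\quad(0\le\lambda\le1),\qquad Z=\lambda^2,\qquad t_\dagger=t_2 .
$$
Then
$$
\epsilon_i^2:=G_i/\mathcal K\asymp\eta\kappa^{-3}e^{-2s_i}\mathsf R(s_i)/\rho .
$$
The right side decreases with $s_i$. Its values at the two ends show that $e^{-3L}\le\epsilon_i\le\varsigma$.

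For $t\ge t_2$ take $\mathfrak m_j=\Lambda^2\epsilon_je^{2L}$. Lemma 5 applies, and
$$
\mathcal K\epsilon^2=Z\sum_iG_i\Theta_i(a)(1+\cos2\vartheta_i).
$$
We treat the terms of (17) in turn.

* By (8) and (10), the non-oscillating part of $\mathcal K\epsilon^2\xi\otimes\xi$ is $\sum\mathcal M_i+O\big((I_0+Q)g_je^{C\gamma D_j}\big)$.
* As in (12), the field $V=Z\sum G_i\Theta_i\cos2\vartheta_i\,F\tau$ is divergence free after a negligible correction. By (11), the oscillating part equals $\xi\otimes V$ up to errors of the type in (17). Moreover $\langle\xi\otimes V\rangle_j\le[\xi]_j\sup|V|\le C(I_0+Q)g_je^{C\gamma D_j}$. No derivative of $\cos2\vartheta_i$ enters this bound.
* We have $[h\,\xi\otimes\xi]_j\le C(I_0+Q)e^{-2\ell}$, and $e^{-2\ell}\le C\kappa_{n+1}g_j/\eta$.

Since $I_0+Q=o(1)$, Lemma 2(b) gives (5).

## 6. The stress in step A

Orient the axes again so that $\ell\approx L=L_n$ at turning point $n$. Section 4 is applied at turning point $n-1$ with the axes exchanged, so its vector $\xi$ is now $B=Fe_1$. We keep its $\mathcal K$, $\Lambda$ and $\varsigma=e^{-L_{n-1}}$. In this section
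$$
S=S_n,\quad\kappa=\kappa_n,\quad\rho=\rho_n,\quad\omega=e^{-2L},\quad\tau=(\omega,1),\quad\mu=(V_n-v)_+,\quad\mathsf w=e^{2L-4\mu}.
$$
Let $t_3$ be the time at which $\mu=100S$, and $t_\dagger$ the time at which $v=V_n$. With $\hat\tau=F^o\tau/|F^o\tau|$, put
$$
\mathcal K'=\int_{t>t_3}e^{4\ell^o}\hat\tau_1\hat\tau_2^3\,dt\asymp\kappa e^{2L}.
$$

### 6.1. The perturbation

Use the coordinates $y=(e^La_1,e^{-L}a_2)$. Let $\psi_1,\psi_2$ be squares of even bump functions such that:

* $\psi_1=1$ on $e^{-P/4}\le|\cdot|\le e^{P/4}$, with support in $e^{-P/3}<|\cdot|<e^{P/3}$;
* $\psi_2=1$ on $[-1,1]$.

With $c_\chi=(3\sup\sqrt\chi)^{-1}$, define a strip carrying a wave:
$$
\zeta_i=z_i\,\psi_1\Big(\frac{y_1}{r_ie^{s_i}}\Big)\psi_2\Big(\frac{y_2}{r_ie^{2s_i}}\Big)+\zeta_i',
$$
$$
\zeta_i'=\lambda c_\chi z_i\,r_ie^{-2s_i}\,\partial_{y_1}\big(\sqrt{\Theta_i}\sin\vartheta_i'\big),\qquad\vartheta_i'=e^{2s_i}(y_1-y_2)/r_i .
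$$
The wave is defined in the first quadrant and extended evenly. It satisfies $\zeta_i'=\lambda c_\chi z_i\sqrt{\Theta_i}\cos\vartheta_i'+O(z_ie^{-s_i})$.

Choose $z_i$ by
$$
\tfrac12(1+z_i)(c_\chi z_i\mathcal K')^2=G_i. \tag{18}
$$
Then $(1+z_i)z_i^2\kappa^3\asymp\eta e^{-s_i-s_*}$. Hence $e^{-S}\le z_i\le e^S$ and $\kappa z_i\le Ce^{-s_i/3}$.

Along the path of perturbations we first multiply the strips by $\lambda_0^2$, for $0\le\lambda_0\le1$, keeping $\lambda=0$. Then we raise $\lambda$ to $1$. Throughout, $Z=\lambda^2$.

Let $\varphi_i(a_2)$ be an even cutoff that vanishes for $|a_2|\le r_iN^{-1/2}$ and equals $1$ for $|a_2|\ge2r_iN^{-1/2}$. In Section 4 take
$$
\alpha_i=\varphi_i\sqrt{2\zeta_i/\mathcal K},\qquad\epsilon_i^2=z_i/\mathcal K .
$$
Then $\varsigma^3\le\epsilon_i\le\varsigma^{1.9}$. Write $\mathcal K\epsilon^2=\zeta+\zeta^\flat$, where $\zeta=\sum\zeta_i$ and
$$
\zeta^\flat=\sum_i\zeta_i\big(\varphi_i^2\cos2\vartheta_i-(1-\varphi_i^2)\big).
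$$

The fields $\zeta^\flat B$ and $\zeta^\flat\zeta_i'B$ are divergence free, up to errors whose effect on the stress is of the type in (17). For the oscillating part this is the argument of Section 5. For the slit, use the stream function $z_i\psi_1\int_0^{a_2}(1-\varphi_i^2)$, cut off at $|a_2|\sim r_i$.

### 6.2. The flow generated by $\zeta_i$

Suppose that $\zeta_i$ is carried by a flow satisfying (10). Let $W_i=\mathsf m_{\hat\tau}[e^{2\ell_i}e_1\otimes e_1]$, where now $\hat\tau$ is parallel to $F_i\tau$. We claim that, up to the Hölder loss of the functions involved,
$$
\big[\mathcal R(\zeta_ie^{2\ell_i}e_1\otimes e_1)-\zeta_i'W_i\big]_j\lessapprox z_i\big(e^{-s_i}\mathsf w+e^{2\ell}(I_0+Q+\omega I_+)\big). \tag{19}
$$

Put $\varkappa=e^{\ell_i-L}$. In the coordinates $y$, two fields are divergence free.

* For the wave, its stream function gives the field $\zeta_i'(1,1)+O(z_ie^{-s_i})e_1$.
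* For the strip, take its odd antiderivative in $y_1$ and cut it off at $|y_1|\sim r_ie^{2s_i}\varkappa^{-2}$. This gives the field $(\zeta_i-\zeta_i')e_2+z_ie^{-s_i}\big(O(1)e_1+O(\varkappa^2)e_2\big)$.

After pushing forward, the corrections have relative size $e^{-s_i}(\varkappa^2+\omega I_+)$. Now use (11) and Lemma 2(c), together with $\mathsf m_{e_2}[e_1\otimes e_1]=0$ and $e^{2\ell}\varkappa^2\lessapprox\mathsf w$. This proves (19).

### 6.3. Between the turning points

For $t_2\le t<t_3$ keep the meaning of $\lessapprox$ from Section 4. Put $\nu_1=e^{-2\mu}+\varsigma^{1/7}$ and
$$
\mathfrak m_j=\Lambda^2\epsilon_je^{2L_{n-1}}+e^{2\ell^o+10S}\nu_1 .
$$
Lemma 5 applies. The last stretch before $V_n$ has slope $1$ and length $10^4S$, so $\int_{t_2}^{t_3}e^{2\ell}dt\le Ce^{-100S}$. Hence $|\ell_j-\ell^o|$, and the quantities $I_0$ and $Q$ of Section 4, are at most $e^{-89S}\nu_1$.

The derivatives of $\zeta_i$ with respect to $\log|a_1|$ and $\log|a_2|$ are at most $Cz_ie^{3S}$. So (8) and (10) give
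$$
B=e^{\ell^o}\big(e_1+O(e^{-85S}\nu_1)\big),\qquad\zeta(a)=\zeta\big((F^o)^{-1}x\big)+O(z_je^{-85S}\nu_1). \tag{20}
$$

Insert (20) in (17). Treat $\zeta^\flat B\otimes B$ by Lemma 2(b). Apply (19) to the exactly linear flow $F^o$. The result is
$$
[\nabla u]_j\lessapprox\epsilon_je^{2L_{n-1}}+e^{2\ell^o+2S}\nu_1,
$$
which proves (5).

### 6.4. The second turning point

At time $t_3$ introduce the new labels $b=F^o(t_3)^{-1}X(t_3,a)$. From now on $p,q,d,\xi$ refer to $\nabla_bX$, and the integrals $I_0,I_+,Q$ start at $t_3$.

The stress propagator after $t_3$ is at most $Ce^{202S}$. So the errors in (17), the term containing $h'$, and all relaxation after $t_3$ contribute $O(e^{2L-1000S})$. This is negligible, because $z_j\mathsf w\ge e^{2L-401S}$. With $\iota=e^{-280S}$, (20) gives
$$
\sigma=\big(h+\zeta(b)+\zeta^\flat+O(\iota z_j)\big)B\otimes B,\qquad B=(1+O(\iota))\Big(\frac{e_1}d+\big(p+O(\iota e^{2\ell(t_3)})\big)\xi\Big). \tag{21}
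$$

Put $\varsigma_j=e^{-(s_j+\mu)/100}$, so that $(1+z_j)\kappa e^{-\mu}\le C\varsigma_j$. Take
$$
\mathfrak m_j=\varsigma_j^{-0.1}z_j\mathsf w .
$$
By (10), the map from the new labels, written in the coordinates $y$, to $x$ is $Ce^{|\ell-L|}$-bi-Lipschitz. So from now on $\lessapprox$ need only allow the smaller factor $Ce^{Cc(s_j+\mu)}\le\varsigma_j^{-0.01}$.

Before the turning point, $R=\rho e^{-\mu}$. After it, (18) gives $\int g_je^{2\ell}dt\lessapprox\varsigma_j^2z_j\mathcal K'$. Integrating the weights, we find
$$
e^{2\ell}(I_0+Q+\iota)+I_++\iota e^{2\ell(t_3)}\lessapprox\varsigma_j^{-0.1}\kappa e^{-\mu}z_j\mathsf w. \tag{22}
$$
Multiplied by $1+z_j$, the right side is at most $\varsigma_j^{0.8}z_j\mathsf w$. The tensor $B\otimes B$ differs from $e^{2\ell}e_1\otimes e_1+p^2\xi\otimes\xi$ by the left side of (22) and a relative error $\iota$. Use (19) for the term $\zeta e^{2\ell}e_1\otimes e_1$, and Lemma 2(b) for the term containing $\zeta^\flat$. We obtain
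$$
\Big[\nabla u-\sum_i\zeta_i'W_i\Big]_j\lessapprox\varsigma_j^{0.8}z_j\mathsf w+\varsigma_j^{-0.2}g_j\mathbf 1_{t\ge t_\dagger}. \tag{23}
$$
Since $\|\zeta_i'W_i\|\lessapprox z_j\mathsf w$, this proves (5) for $t<t_\dagger$.

Off-diagonal entries have zero averages, so (23) controls $E_{21}$ itself. Integrating $\dot p=E_{21}/d^2$ gives
$$
p=-\sum_i\mathcal K_i'(t)\,\zeta_i'+O(\varsigma_j^{0.6}z_j\mathcal K'),\qquad\mathcal K_i'(t)=\int_{t_3}^te^{4\ell_i}\hat\tau_1\hat\tau_2^3 . \tag{24}
$$
By (4), $\ell_i-\ell^o=o(1)$ while $v\le V_n+s_*/2$. Hence $\mathcal K_i'(t)/\mathcal K'=1+o(1)+O(e^{-6w_i})$ for $t\ge t_\dagger$.

Insert (24) in (21), and discard errors of size $\varsigma_j^{0.5}(g_j+z_j\mathsf w)$. Besides the term already treated by (19), two terms remain.

The first is $(h+z_i+\zeta_i')(\mathcal K_i'\zeta_i')^2\,\xi\otimes\xi$.

* By (18), its mean over $\vartheta_i'$ is $\mathcal M_i+o(1)\,O(g_je^{cD_j})$.
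* Its harmonics have the form $A\cos k\vartheta_i'\,\xi\otimes\xi$, with $k=1,2,3$ and $A$ a polynomial in $\sqrt{\Theta_i}$. Use the stream function $r_ie^{-2s_i}A\sin(k\vartheta_i')/k$ and (11). Up to discarded errors, each harmonic is $\xi\otimes V$ with $\operatorname{div}V=0$. It contributes $C(I_0+Q)g_je^{C\gamma D_j}$ to $\langle\sigma\rangle_j$.

The second is, on the $i$th strip,
$$
\zeta^\flat B\otimes B=(B+\mathcal K_i'\zeta_i'\xi)\otimes\zeta^\flat B-\mathcal K_i'\,\xi\otimes\zeta^\flat\zeta_i'B .
$$
The right-hand factors are divergence free up to negligible errors. By (24),
$$
B+\sum_i\mathcal K_i'\zeta_i'\xi=e^\ell e_1+O\big(e^\ell(I_0+\iota)+\varsigma_j^{0.6}z_j\mathcal K'e^{-\ell}\big).
$$
So this term too contributes only discarded errors and $C(I_0+Q)g_je^{C\gamma D_j}$.

Lemma 2(b) now gives (5) for $t\ge t_\dagger$. In every phase, the bound on $\sup|\sigma|$ in (5) follows from the formulas for $\sigma$ and from (3) and (4).

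## 7. The motion of the layers

The field $\mathcal M_i$ is explicit, and is supported within $C(1+D_i)$ annuli of $\mathcal A_i$. So
$$
\Big[\sum_i\mathcal R\mathcal M_i\Big]_j\le C\theta_jg_je^{C\gamma D_j},
$$
with $C$ independent of $C_1$. For large $C_1$, (5) therefore improves (B1).

By the kernel bounds, the average of $\sum_i\mathcal R\mathcal M_i$ on $\mathcal A_j$ is $\sum_{i<j}\mathcal R\mathcal M_i(0)+O(m_j)$. Consecutive averages of the remainder in (5) differ by at most a constant times its seminorm. Start from the annuli where (6) holds, and use Lemma 3 and (4). This gives
$$
\dot w_j=\dot w^o+\sum_{i<j}(\Omega_i+\varrho_i)+O(m_j),\qquad|\varrho_i|\le C\delta\eta\,\theta_iR(v_i)e^{-cD_i}. \tag{25}
$$
For $t\ge t_\dagger$,
$$
\Omega_i=Z\eta\mathsf R'(s_i)\mathsf H(w_i-s_i)\quad(0\le i<J),\qquad\Omega_i=-2Z\eta\mathsf R(s_J)e^{2(w_i-s_J)}\quad(J\le i<J').
$$
In all other cases $\Omega_i=0$. Letting $j\to\infty$ gives the new history.

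Before the window the ramp terms vanish and the mirror terms are negligible. This proves assertion 3 and improves the first part of (B2).

### 7.1. Acceleration

Suppose that $w_i\le s_i+\delta$ at some time in the window. We claim that at this time $w_k=w_i+O(\delta)$ for $i\le k\le J$.

By (B2),
$$
\int(|\Omega_l|+|\varrho_l|)\,dt\le C\eta\big((w_l-s_l)_++\delta e^{-cD_l}\big).
$$
Assume that $|w_l-w_i|\le C'\delta$ for $i\le l<k$. The thresholds $s_l$ increase by $\eta$ at each index, so summation gives
$$
|w_k-w_i|\le C(C'\delta)^2+C\delta+C\eta<C'\delta .
$$
The claim follows by induction on $k$.

Apply the claim to the first index $i\ge0$ with $w_i\le s_i+\delta$, if there is one. All earlier layers have $\mathsf H=1$. If $i>0$, then $w_i=s_i+O(\delta)$. Among the later layers, only those with $s_l\le s_i+C\delta$ can have $\mathsf H\ne0$. Thus (25) becomes
$$
\dot w_j=\dot w^o+Z\big(\mathsf R(w_j\wedge s_j)-\mathsf R(s_0)\big)_++O(\delta)\,\mathsf R(w_j\wedge s_j),\qquad0\le j\le J. \tag{26}
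$$

If $Z\ge e^{-8}$, this improves the speed bounds in (B2). If $Z<e^{-8}$, then $w_j\le s_0+2$ up to time $t_0+1.5/\mathsf R(s_0)$, and the speed bounds are again improved.

Once $w_j\ge s_j$, we have $w_J\ge s_j-1$. The time left before stopping is then at most $Cs_{\rm ex}/\mathsf R(s_j)$, with $C$ absolute. This improves the bound $w_j\le s_j+w_*$.

Let $\beta\in[1,2]$ be the slope of $\log\mathsf R$ just to the right of $s_0$. By (26), with an error below one per cent, a member with $Z\ge\frac12$ needs the time
$$
\frac{\log(Z/Z_o)}{\beta\,(Z-Z_o)\,\mathsf R(s_0)} \tag{27}
$$
after $t_0$ to finish. At $Z=Z_o$ this is read as a limit.

For $Z=1$, (27) is below $1.4/\mathsf R(s_0)$. For $Z=\frac12$ it is more than $1.3$ times its value at $Z=1$, and members with smaller $Z$ are no faster. So some member does finish, and the first to do so has $Z\ge\frac12$.

Its new clock is $V_n+w_J$, joined to the old clock over a unit interval. In step A the new history has $w=w_J+O(\delta)$. It crosses $[S_n-1,S_n+2]$ with speed $(1+O(\delta))Z\mathsf R(S_n)$. So it is ready for step B.

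### 7.2. Reflection

In step B put $x=w_J-s_J$, $\bar\rho=Z\rho_{n+1}$ and $\mathcal I=2\bar\rho\int_{t_\dagger}^te^{2x}$. By (B2), $\mathcal I\le Ce^{2s_{\rm ex}}$.

For $J\le j\le J'$, (25) is a discretization, with $\upsilon=\eta(j-J)$, of Liouville's equation
$$
\partial_\upsilon\partial_ty=-2\bar\rho\,e^{2y},\qquad y|_{\upsilon=0}=x .
$$
Its solution is $y=x-\log(1+\upsilon\mathcal I)$. Apply Gronwall's inequality with respect to the finite measure $d\mathcal I$. This gives $w_j-s_J=y+O(\delta)$, and the time derivatives agree up to $O(\delta)R(v_J)$. So the last part of (B2) is improved.

For the member that finishes first, (26) gives $\dot x=(1+O(\delta))\bar\rho\,e^{x\wedge0}$ for $x\ge-L_n$. The new history is therefore $\ell=-L_{n+1}-y+O(\delta)$, where
$$
y=x-\log(1+2e^x)\quad(x\le0),\qquad y=x-\log(2+e^{2x})\quad(x\ge0).
$$
Thus $y=-|x|+O(1)$. The history turns at $-L_{n+1}+O(1)$, and (2) holds with absolute constants. For $x\ge s_*-2$ we have $y=-x+O(\delta+e^{-s_*})$ and $\dot y=-(1+O(\delta+e^{-s_*}))\bar\rho$. So the history is ready for step A at turning point $n+1$.

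### 7.3. End of the proof of Proposition 4

For $|x|\le\bar r^{1/4}$, (5) and (25) give $|\nabla u|+|\sigma|\le CR(v_J)$, with $C$ independent of $C_2$. Elsewhere we use (6). This improves (B3) and proves assertion 4. All the hypotheses are now improved, so the bootstrap closes.

Finally, $|\epsilon|\le C\varsigma$. Both $\|\epsilon\|_{C^1}$ and the inverse distance from the support of $\epsilon$ to the origin are at most $r^{-2}e^{K'L_{n+1}}$. This is assertion 1. ∎

## 8. Proof of the Theorem

**The first solution.** Fix a smooth symmetric $\Sigma_*\ge0$ on $\mathbb T^2$ that vanishes near $0$ and whose Stokes velocity $U_*$ satisfies $\nabla U_*(0)=\operatorname{diag}(-1,1)$. The kernel in Lemma 3 shows that one exists.

Let $\rho=\rho_2$ and $k=\lceil\sqrt\rho\,\rceil$. In the variables $(\rho t,\,kx,\,ku/\rho,\,\sigma/\rho)$, the Reynolds number lies in $[\mathrm{Re}/2,\mathrm{Re}]$ and the relaxation terms are bounded. The local theory therefore gives $c_*\in(0,\frac1{10})$, independent of $L_0$, with the following property. An unforced rescaled solution that starts $c_*$-close to $(U_*,\Sigma_*)$ in $C^{1,\gamma}\times C^\gamma$ keeps its strain at the origin within $10^{-3}$ of $1$ for a time $3c_*$. In step A we choose $\delta\ll c_*$.

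Take a smooth history $\ell$, with $\ddot\ell(0)=0$, that is ready for step A at $n=2$ and has $\dot w=\rho$ in the window. Put $t^\sharp=t_0+1/\rho$ and $t_\pm=t^\sharp\pm c_*/\rho$. Before the window prescribe
$$
u=\dot\ell\,k^{-1}(\sin kx_1\cos kx_2,\ -\cos kx_1\sin kx_2).
$$
In the window, interpolate to $\rho k^{-1}U_*(kx)$ before time $t_-$.

The stress that evolves from $I$ has, at time $t_-$, size at most $C\kappa_2\rho$ and gradient at most $e^{CL_2}$. Its rescaled $C^\gamma$ norm is therefore $o(1)$. Add to the initial stress the pull-back of $\rho\Sigma_*(kx)$ from time $t_-$ under the homogeneous stress equation. This addition is positive semidefinite and vanishes near $0$.

Let $f$ be the residual of the momentum equation. Switch $f$ off smoothly during a very short interval ending at $t_-$, and evolve without force until $t_+$. After that, prescribe any smooth symmetric continuation of $u$ that completes the window, and let $f$ be the residual again. This solution satisfies the hypotheses of Proposition 4, and $f=0$ on $[t_-,t_+]$.

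**The iteration.** Apply Proposition 4 repeatedly. The windows are nested and shrink to a single time $T_\infty$.

In the first step $Z_o=\beta=1$. By (26), that step stops within $(C\delta+10^{-2}c_*)/\rho$ of $t^\sharp$. The next window has length $o(1)/\rho$. Hence $T_\infty\in(t_-,t_+)$.

On compact subsets of $[0,T_\infty)$ the clocks eventually coincide with one clock $v$. It satisfies $v\to\infty$ and $T_\infty-t\le C/R(v(t))$. By assertion 4, a single $K$ serves for all steps, and all the solutions obey
$$
\|\nabla u(t)\|_\infty+\|\sigma(t)\|_\infty\le CKR(v(t))\le\frac{CK}{T_\infty-t}. \tag{28}
$$

There are two steps for each turning point, and $M>2\,(2\cdot10^6)^2$. So assertion 1 gives $\log\mathcal B_o\le CK'L_{n+1}$ at every step. The perturbations added after turning point $n$ therefore satisfy
$$
\|\epsilon\|_{C^\alpha}\le C\exp\big(-(1-\alpha)S_n/3+\alpha CK'L_{n+1}\big).
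$$
The ratio $S_n/L_{n+1}=10^{-4}M^{-2}$ is constant. So these norms are summable for small $\alpha>0$. The data converge in $C^{1,\alpha}\times C^\alpha$, and the limit satisfies $\sigma_0\ge\frac12I$.

By (28), the solutions are bounded in $C^{1,\alpha}\times C^\alpha$ on compact subsets of $[0,T_\infty)$. A subsequence converges to a solution in that class, with $\nabla u$ and $\sigma$ converging locally uniformly. The limit obeys (28), and its history obeys (2).

At the $k$th turning point, $|\sigma(t,0)|\ge e^{-\mathsf at}e^{2|\ell|}\ge C^{-1}e^{2L_k}$, which tends to infinity. Also $\int^{T_\infty}|\dot\ell|\,dt=\infty$, because $\ell$ is unbounded.

Finally, take $t_-$ as the initial time. At that time $\sigma\ge e^{-\mathsf at_-}F\sigma_0F^T$ is uniformly positive definite. From then on $f=0$, and the solution blows up after the time $T=T_\infty-t_-$. ∎
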